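\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IN}{{\mathbb N}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IR}{{\mathbb R}}
\newcommand{\IK}{{\mathbb K}}
\newcommand{\IO}{{\mathbb O}}
\newcommand{\sR}{{}^*{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\hf}{{\hat f}}
\newcommand{\hg}{{\hat g}}
\newcommand{\hh}{{\hat h}}
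\newcommand{\llb}{{[\![}}
\newcommand{\rrb}{{]\!]}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\st}{st}

\begin{document}
\title[Division by smooth functions and the Nullstellensatz]
{Division by smooth functions and the differentiable Nullstellensatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $\cC^\infty$ functions by which every distribution can be divided; equivalently, the nonzerodivisors which generate closed ideals. The criterion is a semialgebraic condition on a finite jet at each point. It asks that all approximate factors of the function satisfy a form of {\L}ojasiewicz's inequality. We also prove a real Nullstellensatz for arbitrary closed ideals of $\cC^\infty$ functions. It implies Bochnak's conjecture of 1973: a finitely generated ideal consists of all functions vanishing on its zero set if and only if it is closed and real. Neither result assumes analyticity or quasianalyticity.
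\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Let $U$ be an open subset of $\IR^n$, and let $\cC^\infty(U)$ be the Fr\'echet algebra of real-valued smooth functions on $U$. We write $\hf_a\in\IR\llb x\rrb$ for the Taylor series of $f$ at $a$, and $\hat I_a$ for the ideal of Taylor series at $a$ of the elements of an ideal $I$. By Whitney's spectral theorem \cite{Wh}, a function $g$ lies in the closure of $I$ precisely when $\hg_a\in \hat I_a$ for all $a$. An ideal is therefore closed when formal division at all points implies smooth division. For a principal ideal, closedness is dual to Schwartz's problem of dividing distributions by a function.

H\"ormander \cite{Horm} and {\L}ojasiewicz \cite{Loj} proved that one can divide by polynomials and by analytic functions, respectively. Malgrange \cite{Malg} proved that analytic functions generate closed ideals and modules, and Bierstone and Milman \cite{BMsel}, \cite{BMdiv} extended this to quasianalytic functions. Other sufficient conditions are in Tougeron's book \cite{Tou}. Quasianalyticity is far from necessary: $y^2-e^{-1/x^2}$ generates a closed ideal, although $y^2+e^{-1/x^2}$ does not. This article answers two questions about arbitrary smooth functions. By which of them can one divide? And which finitely generated ideals are the ideals of their zero sets?

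Let $|x|=\max|x_i|$. If $F$ is a power series, or a vector of power series, let $|F|_k$ be the largest absolute value of a coefficient of degree at most $k$.

\begin{definition}\label{def:F}
Let $f=(f_1,\ldots,f_q)\in\cC^\infty(U)^q$, and let $N\geq2$ be an integer. We say that $f$ satisfies $(\mathrm F_N)$ at $a\in U$ if the following holds. Whenever $0<\ep\leq 1/N$, and $S\in\IR[x]$, $H\in\IR[x]^q$ are of degree at most $3N$, with
\begin{equation}\label{eq:F}
|S|_{3N},\,|H|_{3N}\leq\ep^{-1/N},\qquad |\hf_a-SH|_{3N}\leq\ep^N,\qquad |S(0)|\leq\ep,
\end{equation}
there exists $b\in\IR^n$ such that $|b|\leq\ep^{1/N}$ and $|S(b)|\leq\ep^2$.
\end{definition}

Thus an approximate factor of $f$ which is small at $a$ has to be much smaller at a nearby real point. By the Tarski--Seidenberg theorem, $(\mathrm F_N)$ says that the $3N$-jet of $f$ at $a$ lies in a fixed semialgebraic set. The main case of the following theorem is $q=1$.

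\begin{theorem}[division]\label{thm:div}
The following conditions on $f\in\cC^\infty(U)^q$ are equivalent.
\begin{enumerate}
\item For every distribution $w$ on $U$, there are distributions $u_1,\ldots,u_q$ such that $\sum f_iu_i=w$.
\item Such distributions exist whenever $w$ is a Radon measure.
\item The zero set of $f$ has empty interior, and $\cC^\infty(U)\cdot f$ is closed in $\cC^\infty(U)^q$.
\item For every compact $K\subset U$, there exists $N$ such that $f$ satisfies $(\mathrm F_N)$ at all points of $K$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:matrix}
Let $\Phi$ be a $p\times q$ matrix of smooth functions on $U$, where $p\leq q$. The system $\Phi u=w$ has a distribution solution for every $w\in\cD'(U)^p$ if and only if the vector of $p\times p$ minors of $\Phi$ satisfies condition \textup{(4)}.
\end{corollary}

We know of no earlier necessary and sufficient condition for division in more than one variable. {\L}ojasiewicz's inequality for $f$ itself has long been known to be necessary \cite[Ch.\,V]{Tou}, but no condition on the size of $f$ alone can characterize division (Example \ref{ex:size}). The analytic and quasianalytic cases are recovered in Example \ref{ex:qa}. Theorem \ref{thm:div}(3) concerns modules with one generator; we do not give a criterion for closedness of a module with several. Division within a Denjoy--Carleman class is a different problem, in which complex zeros also play a decisive part; see Thilliez \cite{Thi} and Belotto da Silva and Kiro \cite{BK}.

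We turn to the second question. An ideal $I$ of a ring is \emph{real} if $g_1^2+\cdots+g_s^2\in I$ implies that all $g_i\in I$. Real ideals are radical. The smallest real ideal containing $I$ is the \emph{real radical} $\sqrt[\IR]{I}$, which consists of all $g$ such that $g^{2k}+\sum h_i^2\in I$ for some $k\geq1$ and finitely many $h_i$. For $I\subset\cC^\infty(U)$, let $Z(I)$ be the zero set of $I$, and let $\cI(Z)$ be the ideal of all smooth functions vanishing on a set $Z$.

\begin{theorem}[Bochnak's conjecture]\label{thm:bochnak}
A finitely generated ideal $I$ of $\cC^\infty(U)$ satisfies $I=\cI(Z(I))$ if and only if it is closed and real.
\end{theorem}

Bochnak \cite{Boch} conjectured this, and proved it for ideals with analytic generators; see also Adkins and Leahy \cite{AL}. Risler \cite{Ris} proved it in dimension two and obtained partial results in dimension three; see also Kondo \cite{Kon}. Acquistapace, Broglia and Nicoara \cite{ABN} proved a modified conjecture, in which the ideal is required to be convex for the pointwise order. To our knowledge, the original statement has remained open for $n\geq3$.

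We deduce it from a Nullstellensatz which makes no assumption on the ideal. An \emph{arc} is a smooth germ $\gamma:(\IR,0)\to U$, possibly constant. A function $g$ is \emph{flat along} $\gamma$ if $g\circ\gamma$ has Taylor series zero at $0$.

\begin{theorem}[Nullstellensatz]\label{thm:null}
Let $I$ be any ideal of $\cC^\infty(U)$. The following conditions on $g\in\cC^\infty(U)$ are equivalent.
\begin{enumerate}
\item $g$ belongs to every closed real ideal containing $I$.
\item $\hg_a\in\sqrt[\IR]{\hat I_a}$, for all $a\in U$.
\item $g$ is flat along every arc along which all elements of $I$ are flat.
\end{enumerate}
Likewise, $g$ belongs to every closed radical ideal containing $I$ if and only if $\hg_a\in\sqrt{\hat I_a}$ for all $a$.
\end{theorem}

The proofs of Theorems \ref{thm:bochnak} and \ref{thm:null} apply without change on a manifold with a countable base.

Our starting point is the method of \cite{BMdiv}. There, Hironaka's formal division is carried out along a finite stratification on which initial exponents are constant, and {\L}ojasiewicz's inequalities are used to pass between strata. Smooth functions provide neither the stratification nor the inequalities. For Theorem \ref{thm:div}, we replace strata by scales. At each infinitesimal scale, $f$ becomes a power series over a valued field, and $(\mathrm F_N)$ says that the factors of this series have real zeros (Section \ref{sec:asym}). We then minimize the initial exponent over all points and all scales (Section \ref{sec:div}). This descent is modelled on H\"ormander's induction on the order of vanishing. For Theorem \ref{thm:null}, we show that smooth functions have an Artin approximation property at a generic point of an arbitrary closed set (Section \ref{sec:generic}). Sections \ref{sec:generic} and \ref{sec:null} can be read directly after Section \ref{sec:formal}.

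\section{Formal division with parameters}\label{sec:formal}
Let $A$ be a commutative ring. The monomials of $A\llb x\rrb^q$ are indexed by \emph{exponents} $\nu=(\al,j)\in\IN^n\times\{1,\ldots,q\}$, which we order lexicographically by $(|\al|,j,\al)$. Each exponent has finitely many predecessors. We write $F_\nu$ for the coefficients of $F$, and $\supp F=\{\nu:F_\nu\neq0\}$. The \emph{initial exponent} of $F\neq0$ is $\exp F=\min\supp F$, and $F_{\exp F}$ is the \emph{initial coefficient}. Let $F^{[\nu]}$ be the series obtained by deleting the terms of exponent less than $\nu$.

Let $G_1,\ldots,G_r\in A\llb x\rrb^q$ have initial exponents $\nu_1,\ldots,\nu_r$. Put $\Delta_i=(\nu_i+\IN^n)\setminus\bigcup_{k<i}(\nu_k+\IN^n)$, and let $\Delta$ be the complement of $\bigcup\Delta_i$.

\begin{theorem}[Hironaka; see {\cite[Thm.\,2.1]{BMdiv}}]\label{thm:hir}
Suppose that $A$ is an integral domain in which the initial coefficients of the $G_i$ are invertible. Then every $F\in A\llb x\rrb^q$ has a unique expression
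$$
F=\sum Q_iG_i+R,\qquad \nu_i+\supp Q_i\subset\Delta_i,\quad \supp R\subset\Delta .
$$
\end{theorem}

In particular, when $r=1$, the series $F$ is a multiple of $G_1$ if and only if $R=0$, and then $F=Q_1G_1$.

\begin{remark}\label{rem:univ}
Apply the theorem to series with indeterminate coefficients. We see that, for fixed $\nu_1,\ldots,\nu_r$, each coefficient of $Q_i$ and $R$ is a universal polynomial, with integer coefficients, in the coefficients of $F$, those of the $G_i$, and the inverses of the initial coefficients. These formulas define the quotients and remainder over any ring in which the initial coefficients are invertible, and they commute with ring homomorphisms.
\end{remark}

\section{Taylor series at asymptotic points}\label{sec:asym}

\subsection{Asymptotic fields}
Fix a nonprincipal ultrafilter on $\IN$, and let $\sR$ be the corresponding ultrapower of $\IR$. Its elements are classes of real sequences, and facts about real numbers are applied to them termwise. An element is \emph{finite} if its absolute value is bounded by a real number; it then has a standard part $\st t\in\IR$. An \emph{asymptotic point} of $U$ is a point $a\in\sR^n$ with finite coordinates such that $\st a\in U$. A sequence $h=(h_j)$ of smooth functions has a Taylor series $\hh_a\in\sR\llb x\rrb$ at such a point. The coefficients of $\hh_a$ are finite if the sequence is bounded in $\cC^\infty(U)$; for example, if it is constant.

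Let $\ep\in\sR$ be a positive infinitesimal, and put
$$
v(t)=\st\frac{\log|t|}{\log\ep}\in[-\infty,+\infty],\qquad v(0)=+\infty.
$$
We call $t$ \emph{moderate} if $v(t)>-\infty$, and \emph{negligible} if $v(t)=+\infty$. The moderate numbers modulo the negligible ones form Robinson's asymptotic field $\IK$. It is an ordered field, complete for the real valuation $v$ \cite{LR}. Let $\IO=\{v\geq0\}$ and $\fm=\{v>0\}$. The residue field $\IO/\fm$ is also ordered, and we denote reduction modulo $\fm$ by a bar.

A series in $\IO\llb x\rrb$ converges at every $b\in\fm^n$, and the substitution $x\mapsto b+x$ is an automorphism of $\IO\llb x\rrb$. For a bounded sequence $h$, let $\tau_ah\in\IO\llb x\rrb$ be the image of $\hh_a$. Taylor's formula gives
\begin{equation}\label{eq:shift}
(\tau_ah)(b+x)=(\tau_{a+b}h)(x),\qquad b\in\fm^n,
\end{equation}
where on the right we use any representative of $b$. All of this notation depends on $\ep$.

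We will use two algebraic facts. Write $x=(x',t)$ and $A=\IO\llb x'\rrb$. First, $A$ is integrally closed. Indeed, a valuation ring of rank one is completely integrally closed, and this property passes to power series \cite[Ch.\,V, \S1.4]{Bou}. Secondly, the Weierstrass theorem holds: if $G\in\IO\llb x\rrb$ and $\bar G(0,t)$ has finite order $d$, then $G$ is a unit times a monic polynomial $P\in A[t]$ with $\bar P(0,t)=t^d$, and $\IO\llb x\rrb/(P)$ is a free $A$-module with basis $1,t,\ldots,t^{d-1}$. The usual proof by successive approximation applies, because $A$ is complete for the ideal $(\pi,x')$, where $\pi\in\fm\setminus\{0\}$ divides the first $d$ coefficients of $G(0,t)$.

\subsection{Factors and their real zeros}
A \emph{factor} of $\tau_af\in\IO\llb x\rrb^q$ means a series $S\in\IO\llb x\rrb$ such that $\tau_af=SH$ for some $H\in\IO\llb x\rrb^q$. Consider the following condition on $f$.

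\smallskip\noindent
(V) \emph{For every positive infinitesimal $\ep$ and every asymptotic point $a$, each noninvertible factor of $\tau_af$ has a zero in $\fm^n$.}

\smallskip
The proof of Theorem \ref{thm:div} will show that (V) is equivalent to (1)--(4). Note that (V) prevents $f$ from being flat at a point $a\in U$, since the constant $\ep$ would then be a factor of $\tau_af=0$. Hence (V) implies that $\overline{\tau_af}\neq0$ at every asymptotic point.

\begin{lemma}\label{lem:FV}
Condition \textup{(4)} of Theorem \ref{thm:div} implies \textup{(V)}.
\end{lemma}

\begin{proof}
Choose $N$ such that $(\mathrm F_N)$ holds in a neighbourhood of $\st a$, and let $\tau_af=SH$. Suppose that $b\in\fm^n$ and $0<v(S(b))<\infty$. Put $\lambda=\frac9{10}v(S(b))$. Truncate $S(b+x)$ and $H(b+x)$ at degree $3N$, and lift their coefficients to $\sR$. By \eqref{eq:shift}, the resulting polynomials satisfy \eqref{eq:F} at the point $a+b$, with $\ep^\lambda$ in place of $\ep$. We obtain $b'$ such that $v(b'-b)\geq\lambda/N$, and such that the truncated series has valuation at least $2\lambda$ at $b'$. The omitted terms have valuation at least $(3N+1)\lambda/N$. Therefore
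$$
v(S(b'))\geq\tfrac95\,v(S(b)),\qquad v(b'-b)\geq\tfrac9{10N}\,v(S(b)).
$$
If $S$ is not invertible, we can iterate, starting from $b=0$. Either we reach a zero of $S$, or we get a Cauchy sequence, whose limit in $\fm^n$ is a zero of $S$.
\end{proof}

\begin{lemma}\label{lem:real}
Assume \textup{(V)}, and put $G=\tau_af$. Let $F\in\IO\llb x\rrb^q$, and suppose that $F(b+x)\in\IK\llb x\rrb\cdot G(b+x)$ for every $b\in\fm^n$. Then $F\in\IO\llb x\rrb\cdot G$.
\end{lemma}

\begin{proof}
In this proof, subscripts denote components. After a permutation of the components and a real linear change of coordinates, we can assume that $\bar G_1(0,t)\neq0$. Thus $G_1$ is a unit times a monic polynomial $P\in A[t]$, as above. The hypothesis for $b=0$ gives $F_1G_i=F_iG_1$ for all $i$. It is therefore enough to show that the remainder $R\in A[t]$ of $F_1$ modulo $P$ is zero.

Suppose it is not. Let $D$ be the monic greatest common divisor of $P$ and $R$ over the field of fractions of $A$, and write $P=DS$, $R=DR'$. Since $A$ is integrally closed, $D$, $S$ and $R'$ belong to $A[t]$. Moreover, $S$ is monic, and $\bar S(0,t)$ is a positive power of $t$; so $S$ is not invertible in $\IO\llb x\rrb$. There are $u,u'\in A[t]$ such that
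\begin{equation}\label{eq:bezout}
uR'+u'S=c\in A\setminus\{0\}.
\end{equation}
For each $i$, $P$ divides $F_1G_i$, and hence $RG_i$. So $S$ divides $R'G_i$, and hence $cG_i$. Since $\IO\llb x\rrb/(S)$ is free over $A$, it follows that $S$ divides $G_i$. By (V), $S$ has a zero $b=(b',b_n)\in\fm^n$.

By hypothesis, $P(b+x)$ divides $R(b+x)$ in $\IK\llb x\rrb$. Therefore $S(b+x)$ divides $R'(b+x)$ and, by \eqref{eq:bezout}, the nonzero series $c(b'+x')$. But $S(b+x)$ is regular of positive order in $t$. By uniqueness of the Weierstrass remainder in $\IK\llb x\rrb$, it cannot divide a nonzero series independent of $t$.
\end{proof}

\subsection{Examples}
Condition (V) is the convenient one to check in practice.

\begin{example}\label{ex:qa}
Suppose that $f$ is analytic or quasianalytic, and nowhere flat. Let $d>0$ be the order of $\overline{\tau_af}$. The derivatives of $f$ of order less than $d$ have values in $\fm$ at $a$. {\L}ojasiewicz's inequality for these derivatives \cite[Thm.\,6.3]{BMsel} gives $b\in\fm^n$ at which $\tau_af$ has order $d$. The order of any series at $b$ is at most the order of its reduction, and orders add under multiplication. So every factor $S$ has the same order at $b$ as $\bar S$ has at $0$. If $S$ is not invertible, then $S(b)=0$. Thus (V) holds.
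\end{example}

\begin{example}\label{ex:size}
Let $\varphi(z)=e^{-1/z^2}$, and consider the functions
$$
f=x^4+y^4+\varphi(z)^2(x^2+y^2),\qquad f'=(x^2+y^2)\bigl(x^2+y^2+\varphi(z)^2\bigr)
$$
on $\IR^3$. Then $f\leq f'\leq2f$. Division by $f'$ is not always possible, because its second factor violates {\L}ojasiewicz's inequality (Lemma \ref{lem:loj}). However, $f$ satisfies (V).

To see this, let $a=(x_0,y_0,z_0)$. If $v(x_0)=0$ or $v(y_0)=0$, then $\tau_af$ is invertible. Otherwise we can assume that $x_0=y_0=0$, by \eqref{eq:shift}. Suppose that $\tau_af$ has a factor $S$ with $S(0)\in\fm\setminus\{0\}$. Set the third variable equal to zero, and put $c=\varphi(z_0)$. By the Weierstrass theorem, $S$ gives a monic factor $S_1\in\IO\llb y\rrb[x]$ of $P=x^4+c^2x^2+y^4+c^2y^2$, with $S_1(0)\in\fm\setminus\{0\}$. Since $S_1(x,0)$ divides $x^2(x^2+c^2)$ and $\IK$ is ordered, we have $S_1(x,0)=x^2+c^2$ and $c\in\fm\setminus\{0\}$. By uniqueness in Hensel's lemma, the factorization is even in $x$; that is, $P=(x^2+B_1(y))(x^2+B_2(y))$. Reducing modulo $\fm$, we get $\bar B_1^2=-y^4$, which is impossible over an ordered field.
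\end{example}

\section{Proof of the division theorem}\label{sec:div}

\subsection{Reduction to estimates}
Let $\|g\|_k$ be the supremum of the absolute values of the derivatives of $g$ of order at most $k$. Consider the following condition.

\smallskip\noindent
$(\mathrm E_k)$ \emph{For every compact $K\subset U$, there exist $m$ and $C$ such that $\|g\|_k\leq C\|gf\|_m$, for all smooth $g$ supported in $K$.}

\smallskip
If $(\mathrm E_k)$ fails for $K$, then there are functions $g_j$ supported in $K$ such that
\begin{equation}\label{eq:fail}
\|g_jf\|_j\leq1,\qquad\|g_j\|_k\geq j.
\end{equation}

The following implications are classical. Condition (2) implies $(\mathrm E_0)$: given \eqref{eq:fail} with $k=0$, the sequence $w(g_j)=\sum_iu_i(f_ig_j)$ would be bounded for every measure $w$, contrary to the Banach--Steinhaus theorem. Condition (3) implies all $(\mathrm E_k)$, by the open mapping theorem.

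Conversely, suppose that all $(\mathrm E_k)$ hold. Then $f$ does not vanish on any nonempty open set. If $g_jf$ converges in $\cC^\infty(U)^q$, then $\chi g_j$ is a Cauchy sequence for every test function $\chi$; this gives (3). Let $w$ be a distribution with compact support, and let $\chi$ be a test function equal to $1$ near $\supp w$. Then $|w(g)|\leq C\|\chi gf\|_m$ for some $C$ and $m$. By the Hahn--Banach theorem, $w=\sum f_iu_i$, where the $u_i$ are supported in $\supp\chi$. A partition of unity gives (1).

Clearly, (1) implies (2). In view of Lemma \ref{lem:FV}, it remains to prove that $(\mathrm E_0)$ implies (4), and that (V) implies all $(\mathrm E_k)$.

\subsection{Necessity of the criterion}
Assume $(\mathrm E_0)$. Let $K$ be compact, and let $m\geq1$ be given by $(\mathrm E_0)$ for a compact neighbourhood $K'$ of $K$. Put $k=m+4m(3m+4)$. Suppose that $N\geq k$ is large, and that $(\mathrm F_N)$ fails at some $a\in K$. Then we have $\ep$, $S$ and $H$ satisfying \eqref{eq:F}, and $|S(x)|>\ep^2$ for $|x|\leq\ep^{1/N}$. In what follows, the constants $C$ do not depend on $N$, $a$, $\ep$, $S$ or $H$.

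Let $r=\ep^{1/(4m)}$. Since $\ep\leq1/N$ and $N$ is large, we have $r\leq\min(\ep^{1/N},1/2)$, and the cube of radius $r$ about $a$ lies in $K'$. On $\{|x|\leq r\}$, the derivatives of $S$ and $H$ of order at most $k+1$ are bounded by $C\ep^{-1/N}$. Put $E(x)=f(a+x)-S(x)H(x)$. By Taylor's formula at order $k$, for $|\al|\leq m$ and $|x|\leq r$,
$$
|\partial^\al E|\leq C\bigl(\ep^N+\ep^{-2/N}r^{k+1-m}\bigr)\leq C\ep^{3m+2}.
$$
On the same set,
$$
|\partial^\al(1/S)|\leq C\ep^{-2(m+1)-m/N}\leq C\ep^{-3m-2}.
$$
Hence the derivatives of $E/S$ of order at most $m$ are bounded by $C$.

Fix a smooth function $\chi$ supported in the open unit cube, with $\chi(0)=1$, and define $g(a+x)=\chi(x/r)/S(x)$. Then $(gf)(a+x)=\chi(x/r)(H+E/S)(x)$. Therefore,
$$
\ep^{-1}\leq|g(a)|\leq C\|gf\|_m\leq Cr^{-m}\ep^{-1/N}\leq C\ep^{-1/2}.
$$
It follows that $N\leq1/\ep\leq C^2$. So $(\mathrm F_N)$ holds on $K$ for all large $N$.

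\subsection{Sufficiency of the criterion}
Assume (V), and suppose that \eqref{eq:fail} holds for some $k$ and $K$. Let $g=(g_j)$ and $h=(g_jf)$. The sequence $h$ is bounded in $\cC^\infty(U)^q$, and $\hh_a=\hg_a\hf_a$ at every asymptotic point $a$. By \eqref{eq:fail}, there is an asymptotic point at which $\hg_a$ has an infinite coefficient. Lemma \ref{lem:finite} below contradicts this.

\begin{lemma}\label{lem:descent}
For every positive infinitesimal $\ep$ and every asymptotic point $a$, we have $\tau_ah\in\IO\llb x\rrb\cdot\tau_af$.
\end{lemma}

\begin{proof}
Call a pair $(a,\ep)$ \emph{bad} if $\tau_ah\notin\IK\llb x\rrb\cdot\tau_af$. By Lemma \ref{lem:real} and \eqref{eq:shift},
\begin{equation}\label{eq:bad}
\tau_ah\notin\IO\llb x\rrb\cdot\tau_af\quad\Longrightarrow\quad(a+b,\ep)\text{ is bad for some }b\in\fm^n.
\end{equation}
So it is enough to show that there are no bad pairs. If there are, choose one for which $\nu=\exp\tau_af$ is smallest.

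Let $\eta(y)$ be the largest absolute value of a coefficient of $\hf_y$ of exponent less than $\nu$ (zero if there is none). This is a continuous function on $U$, which we extend to asymptotic points. Let $c(y)$ be the coefficient of exponent $\nu$. When $c(y)\neq0$, let $R(y)$ be the remainder of $\hh_y$ on division by $\hf_y^{[\nu]}$, over $\sR$.

Suppose that $y-a$ is negligible. Then $\tau_yf=\tau_af$ and $\tau_yh=\tau_ah$. Hence $\eta(y)$ is negligible and $c(y)$ is not. By Remark \ref{rem:univ}, $R(y)$ has moderate coefficients, and its image over $\IK$ is the remainder of $\tau_ah$ on division by $\tau_af$. Since $(a,\ep)$ is bad,
\begin{equation}\label{eq:rem}
\text{some coefficient of }R(y)\text{ is not negligible.}
\end{equation}
But $\hh_y$ is a multiple of $\hf_y$. It follows that $\hf_y\neq\hf_y^{[\nu]}$; that is, $\eta(y)>0$.

We now choose $y$ so that $\eta$ is almost minimal near $y$, as in Ekeland's variational principle. Write $\eta(a)=\ep^{\Lambda^2}$, where $\Lambda>0$ is infinite. Let $y$ minimize
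$$
\eta(y)^{1/\Lambda}+\tfrac12|y-a|
$$
on a closed cube of small real radius about $a$. (The minimum is attained termwise.) Then $\eta(y)\leq\eta(a)$ and $|y-a|\leq2\ep^\Lambda$, so that $y-a$ is negligible. Put $\ep'=\eta(y)>0$. If $|y'-y|\leq(\ep')^{1/\Lambda}$, then minimality gives $\eta(y')^{1/\Lambda}\geq\frac12(\ep')^{1/\Lambda}$. Since $\ep'\leq\ep^{\Lambda^2}\leq2^{-\Lambda}$, we conclude that
\begin{equation}\label{eq:ekeland}
|y'-y|\leq(\ep')^{1/\Lambda}\quad\Longrightarrow\quad\eta(y')\geq(\ep')^2.
\end{equation}

Pass to the scale $\ep'$, and use primes for the objects it defines. We have $v'(\ep)=0$. Therefore $c(y)$ and the coefficient in \eqref{eq:rem} are units of $\IO'$, while $\eta(y)\in\fm'$. Over the residue field $\IO'/\fm'$, the reduction of $\tau'_yf$ thus has initial exponent $\nu$. By Remark \ref{rem:univ}, dividing the reduction of $\tau'_yh$ by it leaves a nonzero remainder. Hence $\tau'_yh\notin\IO'\llb x\rrb\cdot\tau'_yf$.

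By \eqref{eq:bad}, there is a bad pair $(y',\ep')$ with $v'(y'-y)>0$. Since $1/\Lambda$ is infinitesimal, \eqref{eq:ekeland} applies to $y'$, and $\eta(y')$ is not negligible at the scale $\ep'$. This means that $\exp\tau'_{y'}f<\nu$, contrary to the choice of $\nu$.
\end{proof}

\begin{lemma}\label{lem:finite}
At every asymptotic point $a$, all coefficients of $\hg_a$ are finite.
\end{lemma}

\begin{proof}
Write $F=\hf_a$, $G=\hg_a$ and $H=\hh_a$. Then $H=GF$, and the coefficients of $F$ and $H$ are finite. For each exponent $\nu\geq\exp F$, put $\eta_\nu=\max_{\mu\leq\nu}|F_\mu|$. Let $\cM_\nu\subset\sR$ be the ring of numbers whose absolute value is bounded by $(2+1/\eta_\nu)^l$, for some $l\in\IN$. These rings decrease as $\nu$ increases. Since $f$ is not flat at $\st a$, the ring $\cM_\nu$ consists of the finite numbers when $\nu$ is large. We prove by induction that $G\in\cM_\nu\llb x\rrb$ for all $\nu\geq\exp F$.

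For $\nu=\exp F$, this follows from Remark \ref{rem:univ}. Suppose that $G\in\cM_\mu\llb x\rrb$, and let $\nu$ be the successor of $\mu$. We can assume that $\cM_\nu\neq\cM_\mu$. Then $\ep:=\eta_\mu$ is infinitesimal, and $|F_\nu|=\eta_\nu$. At the scale $\ep$, the ring $\cM_\mu$ is the ring of moderate numbers, and $v(F_\nu)=0$.

Thus $G$ has an image in $\IK\llb x\rrb$, whose product with $\tau_af$ is $\tau_ah$. By Lemma \ref{lem:descent}, this image lies in $\IO\llb x\rrb$. Reducing modulo $\fm$, we get $\bar H=\bar G\bar F$, where $\bar F$ is also the reduction of $F^{[\nu]}$ and has initial exponent $\nu$. Let $Q\in\cM_\nu\llb x\rrb$ be the quotient of $H$ on division by $F^{[\nu]}$. By Remark \ref{rem:univ} and uniqueness of division, $\bar Q=\bar G$. The coefficients of $G-Q$ are therefore infinitesimal, and $G\in\cM_\nu\llb x\rrb$.
\end{proof}

This completes the proof of Theorem \ref{thm:div}.

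\begin{proof}[Proof of Corollary \ref{cor:matrix}]
Let $L$ be the algebraic dual of $\cD'(U)$, regarded as a $\cC^\infty(U)$-module. The map $\Phi:\cD'(U)^q\to\cD'(U)^p$ is surjective if and only if its transpose $L^p\to L^q$ is injective. By McCoy's theorem for modules \cite[Ch.\,3]{Nor}, the transpose is injective if and only if no nonzero element of $L$ is annihilated by all the $p\times p$ minors $f_i$ of $\Phi$. This says that $\sum f_i\cD'(U)=\cD'(U)$, which is condition (1) of Theorem \ref{thm:div}.
\end{proof}

\section{Formal solutions along a closed set}\label{sec:generic}
A subset of a closed set $B\subset U$ is \emph{residual} if it contains a countable intersection of dense relatively open subsets of $B$. By Baire's theorem, countably many residual subsets of a nonempty $B$ have a common point.

\begin{theorem}\label{thm:generic}
Let $B$ be a closed subset of $U$, and let $P$ be a finite system of polynomials in $Y=(Y_1,\ldots,Y_p)$ with coefficients in $\cC^\infty(U)$. Then the following holds for all $b$ in a residual subset of $B$. If $\hat P_b(Y)=0$ has a solution in $\IR\llb x\rrb^p$, then there are a neighbourhood $V$ of $b$ and $y\in\cC^\infty(V)^p$ such that $P(y)$ is flat at every point of $B\cap V$.
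\end{theorem}

The proof occupies the rest of this section.

\subsection{A smallest manifold containing $B$}
The reduction which follows is familiar from the study of {\L}ojasiewicz ideals \cite[Ch.\,V]{Tou}. For $b\in B$, let $d(b)$ be the least dimension of a smooth submanifold containing a neighbourhood of $b$ in $B$. The function $d$ is upper-semicontinuous and takes finitely many values, so it is locally constant on a dense open subset of $B$. It is enough to treat each of countably many open pieces covering this subset. After a change of coordinates, we can therefore assume that
$$
U=\Omega\times\Omega'\subset\IR^d\times\IR^e,\qquad B\subset\Omega\times\{0\},\qquad d(b)=d\ \text{ for all }b\in B.
$$
We write $(z,t)$ for the coordinates, and regard $B$ as a subset of $\Omega$.

Let $\omega\subset\Omega$ be open. If $c\in\cC^\infty(\omega)$ vanishes on $B\cap\omega$, then so do its first derivatives, by minimality of $d$. Hence $c$ is flat on $B\cap\omega$. A smooth function defined near $\omega\times\{0\}$ has a Taylor series in $t$, which is an element $F(z,t)$ of $\cC^\infty(\omega)\llb t\rrb$. By Borel's lemma, every element arises in this way. We have just seen that the function is flat on $B\cap\omega$ if and only if $F(z,t)=0$ for all $z\in B\cap\omega$.

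Let $\cE_b$ be the ring of smooth germs at $b\in B$, modulo those which are flat on a neighbourhood of $b$ in $B$. Then each $F\in\cC^\infty(\omega)\llb t\rrb$ with $b\in\omega$ determines an element of $\cE_b$. This element is zero precisely when $F(z,t)=0$ for all $z\in B$ near $b$. Our task is to solve $P=0$ in $\cE_b$.

\subsection{A Noetherian ring at a generic point}
Let $\omega$ range over a countable base of open subsets of $\Omega$. Choose countable subrings $\cA(\omega)\subset\cC^\infty(\omega)\llb t\rrb$ with the following properties.
\begin{enumerate}
\item $\cA(\omega)$ contains $\IQ[t]$ and the series of the coefficients of $P$.
\item The rings are stable under restriction and under each $\partial/\partial t_i$.
\item Let $F,G_1,\ldots,G_r\in\cA(\omega)$, and let $\nu_i\in\IN^e$ be such that the coefficient of $t^{\nu_i}$ in $G_i$ has no zero in $\omega$. Then the quotients of $F$ on division by $G_1^{[\nu_1]},\ldots,G_r^{[\nu_r]}$ belong to $\cA(\omega)$.
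\end{enumerate}
The quotients in (3) are defined by Remark \ref{rem:univ}. Such rings exist because we are closing a countable set under countably many operations, each with finitely many arguments.

For $F\in\cA(\omega)$, the set $\{z\in B\cap\omega:F(z,t)=0\}$ is closed in $B\cap\omega$. Its boundary in $B\cap\omega$ is nowhere dense in $B$. The points of $B$ outside all these boundaries form a residual set. Fix such a point $b$, and put
$$
W=\{F(b,t):\ F\in\cA(\omega),\ b\in\omega\}\subset\IR\llb t\rrb.
$$
This is a subring. If $F(b,t)=0$, then $F(z,t)=0$ for all $z\in B$ near $b$. So there is a well-defined homomorphism
$$
\iota:W\to\cE_b,
$$
which takes $F(b,t)$ to the class of $F$. The value of $\iota(F)$ at $b$ is the constant term of $F$.

Recall that a homomorphism of Noetherian rings is \emph{regular} if it is flat and has geometrically regular fibres.

\begin{lemma}\label{lem:regular}
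The ring $W$ is Noetherian, and the inclusion $W\to\IR\llb t\rrb$ is regular.
\end{lemma}

\begin{proof}
Let $F,G_1,\ldots,G_r\in W$, with $G_i\neq0$. Represent these series on a common $\omega$, small enough that the coefficients of exponent $\nu_i=\exp G_i$ have no zeros. By (3) and Remark \ref{rem:univ}, the quotients of $F$ on division by the $G_i$ belong to $W$. Hence so does the remainder.

Dividing $F$ by $t_1,\ldots,t_e$, we see that $F(0)\in W$ and $F-F(0)\in(t)W$. Dividing $1$ by $F$, we see that $F$ is invertible in $W$ if $F(0)\neq0$. Thus $k=W\cap\IR$ is a field, and $W$ is a local ring with maximal ideal $(t)W$ and residue field $k$.

Let $J\neq0$ be an ideal of $W$. The set of initial exponents of elements of $J$ is stable under addition of $\IN^e$. So it equals $\bigcup(\exp G_i+\IN^e)$, for finitely many $G_i\in J$. The remainder of any $F\in J$ on division by the $G_i$ lies in $J$ and has support outside this set; it is therefore zero. This shows that $W$ is Noetherian. Its associated graded ring is $k[t]$, so that $W$ is regular of dimension $e$.

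We now use two known results. The first is Matsumura's Jacobian criterion \cite[Thm.\,102]{Mat}. It implies that a regular local ring of dimension $e$, with a coefficient field $k$ of characteristic zero, is excellent if it has elements $t_j$ and $k$-derivations $D_i$ such that $D_it_j=\delta_{ij}$ for $1\leq i,j\leq e$. By (2), $W$ is excellent. The second is Andr\'e's theorem \cite{And}: a flat local homomorphism from an excellent local ring to a Noetherian local ring is regular if its closed fibre is geometrically regular.

The inclusion $W\to\IR\llb t\rrb$ is flat, by the local criterion for flatness, because $t_1,\ldots,t_e$ is a regular sequence in $\IR\llb t\rrb$. Its closed fibre is $\IR$, which is geometrically regular over $k$ since the characteristic is zero. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}
Let $b$ be as above, and suppose that $\hat P_b(Y)=0$ has a solution in $\IR\llb z-b,t\rrb^p$. Setting $z=b$, we get a solution in $\IR\llb t\rrb^p$ of a system $P^0(Y)=0$ with coefficients in $W$, where $\iota(P^0)=P$. This solution is a homomorphism of $W$-algebras $W[Y]/(P^0)\to\IR\llb t\rrb$.

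Popescu's theorem \cite{Pop} says that a regular homomorphism of Noetherian rings is a filtered colimit of smooth algebras. By Lemma \ref{lem:regular}, our homomorphism factors as
$$
W[Y]/(P^0)\longrightarrow C\longrightarrow\IR\llb t\rrb,
$$
where $C$ is smooth over $W$. Evaluation at $t=0$ gives a homomorphism $C\to\IR$. After inverting an element outside its kernel, we can assume that
$$
C=W[Z_1,\ldots,Z_s]/(G_1,\ldots,G_l),
$$
where an $l\times l$ minor of $\partial G/\partial Z$ is invertible in $C$.

Represent the coefficients of $\iota(G)$ by smooth germs at $b$. The homomorphism $C\to\IR$ gives a real solution of these equations at the point $b$, at which the minor does not vanish. By the implicit function theorem, this solution extends to a smooth solution near $b$. We obtain a homomorphism $C\to\cE_b$ extending $\iota$. The images of $Y_1,\ldots,Y_p$ solve $P=0$ in $\cE_b$.\qed

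\section{Proof of the Nullstellensatz}\label{sec:null}

\subsection{Proof of Theorem \ref{thm:null}}
Merrien's formal real Nullstellensatz \cite{Mer} (see also \cite[Ch.\,IV]{Ruiz}) says that a series lies in the real radical of an ideal of $\IR\llb x\rrb$ if and only if it vanishes on every formal arc $\gamma\in(t\IR\llb t\rrb)^n$ on which the ideal vanishes. By Borel's lemma, every formal arc is the Taylor series of a smooth one. Hence (2) and (3) are equivalent.

Every ideal of $\IR\llb x\rrb$ is closed for coefficientwise convergence. The functions satisfying (2) therefore form a closed real ideal containing $I$. So (1) implies (2).

Now assume (2), and let $J$ be a closed real ideal containing $I$. Let $B$ be the closure in $U$ of the set
$$
\{a\in U:\ \hg_a\notin\hat J_a\}.
$$
By Whitney's spectral theorem, it is enough to show that $B$ is empty. Suppose it is not.

Choose a dense sequence $f_1,f_2,\ldots$ in $I$. The Taylor series of the $f_j$ generate $\hat I_a$ at every point $a$, again because ideals of $\IR\llb x\rrb$ are closed. Consider the countably many equations
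$$
g^{2k}+\sum_{i=1}^sY_i^2-\sum_{j=1}^rf_jY'_j=0,\qquad k,r,s\geq1.
$$
By (2), at each point of $U$, at least one of them has a formal solution. Choose $b\in B$ in all the residual sets which Theorem \ref{thm:generic} associates to these equations. We obtain $k$, a neighbourhood $V$ of $b$, and functions $h_i,u_j\in\cC^\infty(V)$ such that
\begin{equation}\label{eq:cert}
g^{2k}+\sum h_i^2-\sum f_ju_j\quad\text{is flat at every point of }B\cap V.
\end{equation}

Let $\chi$ be a smooth function with compact support in $V$, equal to $1$ near $b$. Put
$$
w=(\chi g^{k+1})^2+\sum(\chi gh_i)^2=\chi^2g^2\Bigl(g^{2k}+\sum h_i^2\Bigr)\in\cC^\infty(U).
$$
Then $\hat w_a\in\hat J_a$ for every $a\in U$. This is clear outside $\supp\chi$. On $B\cap V$, it follows from \eqref{eq:cert}. On $V\setminus B$, it holds because $\hg_a\in\hat J_a$. Since $J$ is closed, $w\in J$. Since $J$ is real, $\chi g^{k+1}\in J$. Hence $(\chi g)^{k+1}\in J$, and therefore $\chi g\in J$. But then $\hg_a\in\hat J_a$ for all $a$ near $b$, which contradicts $b\in B$. Thus (2) implies (1).

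The assertion about radical ideals is proved in the same way, using the equations $g^k=\sum f_jY'_j$ and the function $w=(\chi g)^{k+1}$.\qed

\subsection{Proof of Theorem \ref{thm:bochnak}}
We include the short proof of a classical lemma \cite[Ch.\,V]{Tou}.

\begin{lemma}\label{lem:loj}
Suppose that $I=(f_1,\ldots,f_q)$ is closed, and let $a\in Z=Z(I)$. Then there are $m\geq1$ and $C$ such that
\begin{equation}\label{eq:loj}
\dist(x,Z)^m\leq C\sum|f_i(x)|,\quad\text{for all }x\text{ near }a.
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be a compact neighbourhood of $a$. By the open mapping theorem, there are $m\geq1$ and $C$ such that every $\phi\in I$ with compact support can be written as $\sum u_if_i$, where $\sup_K|u_i|\leq C\|\phi\|_m$. If $x\notin Z$ is close to $a$, we can choose $\phi$ supported outside $Z$, with $\phi(x)=1$ and $\|\phi\|_m\leq C'\dist(x,Z)^{-m}$. Then $\phi\in I$. Evaluate its expression at $x$.
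\end{proof}

\begin{corollary}\label{cor:loj}
Let $I$ be an ideal with zero set $Z$. Suppose that, near each point of $Z$, finitely many elements of $I$ satisfy an inequality \eqref{eq:loj}. Then $\cI(Z)$ is the smallest closed real ideal containing $I$.
\end{corollary}

\begin{proof}
Clearly, $\cI(Z)$ is closed and real, and contains $I$. Let $g\in\cI(Z)$, and let $\gamma$ be an arc along which all elements of $I$ are flat. Then $\gamma(0)\in Z$. By \eqref{eq:loj},
$$
|g(\gamma(t))|\leq C\dist(\gamma(t),Z)=O(|t|^l),\quad\text{for every }l.
$$
So $g$ is flat along $\gamma$, and Theorem \ref{thm:null} applies.
\end{proof}

If $I=\cI(Z(I))$, then $I$ is closed and real. Conversely, if $I$ is finitely generated, closed and real, then $I=\cI(Z(I))$, by Lemma \ref{lem:loj} and Corollary \ref{cor:loj}. This proves Theorem \ref{thm:bochnak}.

\begin{remark}
Finite generation cannot be omitted: the functions flat at a given point form a closed real ideal.

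Nor can Theorem \ref{thm:bochnak} be proved by showing that each $\hat I_a$ is real. Let $f=x^2+y^2-\varphi(z)^2$, where $\varphi(z)=e^{-1/z^2}$. Then $(\hf_0)=(x^2+y^2)$ is not real. Nevertheless, $f$ generates the ideal of its zero set. This is clear away from the origin, where $f$ has only regular zeros. Near the origin, Malgrange's preparation theorem gives $g=Qf+r_0(y,z)+xr_1(y,z)$. If $g$ vanishes on the zeros of $f$, then $r_0$ and $r_1$ vanish where $|y|<\varphi(z)$, and so are flat on $\{|y|\leq\varphi(z)\}$. Outside this set, $f\geq(|y|-\varphi(z))^2$. Hence $r_0/f$ and $r_1/f$ extend smoothly by zero.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABN} F. Acquistapace, F. Broglia and A. Nicoara, \emph{A Nullstellensatz for {\L}ojasiewicz ideals}, Rev. Mat. Iberoam. \textbf{30} (2014), 1479--1487.

\bibitem{AL} W.A. Adkins and J.V. Leahy, \emph{A Nullstellensatz for analytic ideals of differentiable functions}, Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Natur. (8) \textbf{60} (1976), 90--94.

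\bibitem{And} M. Andr\'e, \emph{Localisation de la lissit\'e formelle}, Manuscripta Math. \textbf{13} (1974), 297--307.

\bibitem{BK} A. Belotto da Silva and A. Kiro, \emph{Division and noetherianity in quasianalytic Denjoy--Carleman classes}, arXiv:2610.40265.

\bibitem{BMsel} E. Bierstone and P.D. Milman, \emph{Resolution of singularities in Denjoy--Carleman classes}, Selecta Math. (N.S.) \textbf{10} (2004), 1--28.

\bibitem{BMdiv} E. Bierstone and P.D. Milman, \emph{Malgrange division by quasianalytic functions}, arXiv:1606.07824.

\bibitem{Boch} J. Bochnak, \emph{Sur le th\'eor\`eme des z\'eros de Hilbert ``diff\'erentiable''}, Topology \textbf{12} (1973), 417--424.

\bibitem{Bou} N. Bourbaki, \emph{Alg\`ebre commutative, Chapitres 5 et 6}, Hermann, Paris, 1964.

\bibitem{Horm} L. H\"ormander, \emph{On the division of distributions by polynomials}, Ark. Mat. \textbf{3} (1958), 555--568.

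\bibitem{Kon} H. Kondo, \emph{A Nullstellensatz for ideals of $C^\infty$ functions in dimension 2}, Hokkaido Math. J. \textbf{38} (2009).

\bibitem{LR} A.H. Lightstone and A. Robinson, \emph{Nonarchimedean fields and asymptotic expansions}, North-Holland, Amsterdam, 1975.

\bibitem{Loj} S. {\L}ojasiewicz, \emph{Sur le probl\`eme de la division}, Studia Math. \textbf{18} (1959), 87--136.

\bibitem{Malg} B. Malgrange, \emph{Ideals of differentiable functions}, Oxford Univ. Press, London, 1966.

\bibitem{Mat} H. Matsumura, \emph{Commutative algebra}, 2nd ed., Benjamin/Cummings, Reading, Mass., 1980.

\bibitem{Mer} J. Merrien, \emph{Un th\'eor\`eme des z\'eros pour les id\'eaux de s\'eries formelles \`a coefficients r\'eels}, C. R. Acad. Sci. Paris S\'er. A \textbf{276} (1973), 1055--1058.

\bibitem{Nor} D.G. Northcott, \emph{Finite free resolutions}, Cambridge Univ. Press, Cambridge, 1976.

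\bibitem{Pop} D. Popescu, \emph{General N\'eron desingularization and approximation}, Nagoya Math. J. \textbf{104} (1986), 85--115; see also The Stacks Project, Tag 07GC.

\bibitem{Ris} J.-J. Risler, \emph{Le th\'eor\`eme des z\'eros pour les id\'eaux de fonctions diff\'erentiables en dimension 2 et 3}, Ann. Inst. Fourier \textbf{26} (1976), no.~3, 73--107.

\bibitem{Ruiz} J.M. Ruiz, \emph{The basic theory of power series}, Vieweg, Braunschweig, 1993.

\bibitem{Thi} V. Thilliez, \emph{On closed ideals in smooth classes}, Math. Nachr. \textbf{227} (2001), 143--157.

\bibitem{Tou} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, Berlin, 1972.

\bibitem{Wh} H. Whitney, \emph{On ideals of differentiable functions}, Amer. J. Math. \textbf{70} (1948), 635--658.

\end{thebibliography}

\end{document}
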